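\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Exceptional times for percolation under arbitrary exclusion dynamics}
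\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let critical percolation on the sites of the triangular lattice, or on the edges of $\Z^2$, evolve as an exclusion process with kernel $K$. Garban and Vanneuville proved that an infinite cluster appears at \textbf{exceptional times} when $K$ is a sufficiently heavy-tailed power law, and they conjectured that this happens for every symmetric kernel with zero diagonal. We prove that it happens for \textbf{every doubly stochastic kernel} with zero diagonal. This includes the nearest-neighbour process, asymmetric processes, and kernels without translation invariance. The Hausdorff dimension of the set of exceptional times does not depend on $K$: it equals $1-\beta$, where $\beta$ is the upper critical exponent of the percolation probability. On the triangular lattice this is the conjectured value $31/36$. On $\Z^2$ it is positive, and it is $31/36$ if one uses the value of $\beta$ given in a recent preprint. We also obtain the sharp noise sensitivity of crossing events under all symmetric kernels. The proofs compare the resolvent of the exclusion process with that of the i.i.d.\ dynamics by means of a local surgery.
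\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Dynamical percolation}

We work with two models: site percolation on the triangular lattice $\T$ and bond percolation on $\Z^2$. Let $\I$ be the set of sites in the first case and the set of edges in the second. Its elements are called \textbf{bits}. Under the product measure $\Pro_p$ on $\Omega=\{-1,1\}^{\I}$, each bit is open (state $1$) with probability $p$. Put $\theta(p)=\Pro_p[0\leftrightarrow\infty]$. In both models $\theta(p)>0$ if and only if $p>1/2$.

In the \textbf{i.i.d.\ dynamical percolation} of H\"aggstr\"om, Peres and Steif \cite{HPS97}, one starts from $\Pro_{1/2}$ and resamples each bit at rate one. At a fixed time all clusters are a.s.\ finite, and a time at which some cluster is infinite is called \textbf{exceptional}. Schramm and Steif \cite{SS10} showed that such times exist on $\T$. Garban, Pete and Schramm \cite{GPS10} showed that they form a set of Hausdorff dimension $31/36$ on $\T$, and that they also exist on $\Z^2$. Both results come from quantitative forms of the noise sensitivity theorem of Benjamini, Kalai and Schramm \cite{BKS99}. A non-spectral approach was later found by Tassion and Vanneuville \cite{TV20}.

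\subsection{Percolation under exclusion dynamics}

We now regard the open bits as particles, which move but are neither created nor destroyed.

\begin{defi}\label{d.exclusion}
A \textbf{kernel} is a function $K:\I\times\I\to[0,1]$ such that, for every $x\in\I$,
\[
K(x,x)=0,\qquad \sum_y K(x,y)=\sum_y K(y,x)=1\,.
\]
The \textbf{$K$-exclusion dynamical percolation} $(\omega_K(t))_{t\ge0}$ is the Markov process with initial law $\Pro_{1/2}$ and generator
\[
Lh(\omega)=\sum_{x,y}K(x,y)\,\un_{\{\omega_x=1,\ \omega_y=-1\}}\big(h(\omega^{xy})-h(\omega)\big)\,,
\]
where $\omega^{xy}$ is $\omega$ with the states of $x$ and $y$ exchanged. We write $\calT$ for its set of exceptional times.
\end{defi}

The condition on the column sums is exactly what makes the process stationary, see \eqref{e.inv}. If $K$ is symmetric, the process can also be described by exchanging the states of each pair $\{x,y\}$ at rate $K(x,y)$.

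Broman, Garban and Steif \cite{BGS13} introduced this noise in the symmetric case. They proved that crossings of a box of size $n$ are sensitive to exchanges of range $n^{a}$, for any $a>0$, and left the nearest-neighbour case open. Garban and Vanneuville \cite{GV19} then treated the kernels $K^\alpha(x,y)\propto\|x-y\|^{-2-\alpha}$. Their Theorem~1.5 gives exceptional times for small $\alpha$. On $\T$ it covers $\alpha<217/816$ and gives
\[
1-\frac5{36}\Big(1-\frac{68}{21}\alpha\Big)^{-1}\le\dim_H\calT\le\frac{31}{36}\,.
\]
They also obtain a slight, non-explicit improvement of these bounds, and the value $31/36$ for certain kernels with logarithmic tails. We know of no later progress on the following conjecture.

\begin{conj}[{\cite[Conjecture 1.7]{GV19}}]\label{c.GV}
For both models and all symmetric kernels, $\calT$ is a.s.\ non-empty and has Hausdorff dimension $31/36$.
\end{conj}

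The first two open questions in \cite[Section 6]{GV19} concern asymmetric kernels and local kernels.

\subsection{Main results}

Define the static exponent
\[
\beta:=\limsup_{t\searrow0}\frac{\log\theta(1/2+t)}{\log t}\,.
\]
In both models $\beta<1$, see \eqref{e.reg}. On $\T$ one has $\beta=5/36$ \cite{Kes87,LSW02,SW01}. Throughout the paper, the constants $c$ and $C$, and those hidden in $\asymp$, \textbf{do not depend on the kernel}.

\begin{thm}\label{t.main}
Let $K$ be any kernel on the sites of $\T$ or on the edges of $\Z^2$.
\begin{enumerate}
\item A.s., for every non-empty open interval $J\subseteq(0,\infty)$,
\[
\dim_H(\calT\cap J)=1-\beta>0\,.
\]
In particular, exceptional times exist, and on $\T$ their dimension is $31/36$.
\item For $t\in(0,1/4]$,
\[
\Pro\big[\exists s\in[0,t]:\ 0\leftrightarrow\infty\text{ in }\omega_K(s)\big]\asymp\theta(1/2+t)\,.
\]
\end{enumerate}
\end{thm}

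\begin{rem}\label{r.Z2}
Theorem~\ref{t.main} proves Conjecture~\ref{c.GV} on $\T$ and its existence part on $\Z^2$, and it removes the symmetry assumption. It also shows that the value $31/36$ on $\Z^2$ is \emph{equivalent} to the static statement $\beta=5/36$. The asymptotics $\theta(p)=(p-1/2)^{5/36+o(1)}$ for bond percolation on $\Z^2$ is stated in the recent preprint \cite{Ope26}, as a corollary of conformal invariance. Together with that result, Theorem~\ref{t.main} gives the whole conjecture. We have not checked \cite{Ope26}, and none of our proofs uses it.
\end{rem}

For symmetric kernels we also control correlations at a fixed time. Let $f_R$ be the indicator of the event that an open path joins $0$ to $\partial[-R,R]^2$, and let $g_n$ be the indicator of an open left-right crossing of $[-n,n]^2$. The arm probabilities $\alpha_1,\alpha_4$ and the length $\rho$ are recalled in Subsection~\ref{ss.arm}.

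\begin{thm}\label{t.corr}
For every symmetric kernel $K$, every $t\in(0,1/2]$ and every $R\ge\rho(1/t)$,
\[
\E\big[f_R(\omega_K(0))\,f_R(\omega_K(t))\big]\asymp\frac{\alpha_1(R)^2}{\theta(1/2+t)}\,.
\]
\end{thm}

\begin{thm}\label{t.cross}
Let $(K_n)$ be any sequence of symmetric kernels and let $t_n\in(0,1]$.
\begin{enumerate}
\item If $t_n\,n^2\alpha_4(n)\to\infty$, then $\Cov\big(g_n(\omega_{K_n}(0)),g_n(\omega_{K_n}(t_n))\big)\to0$.
\item If $t_n\,n^2\alpha_4(n)\to0$, then $\Pro\big[g_n(\omega_{K_n}(0))\ne g_n(\omega_{K_n}(t_n))\big]\to0$.
\end{enumerate}
\end{thm}

Thus crossings are sensitive to nearest-neighbour exclusion, as asked in \cite{BGS13}, and the threshold is the one found in \cite{GPS10} for i.i.d.\ noise.

\paragraph{Organization of the paper.} Section~\ref{s.back} gathers the known results that we use and states our key estimate, Theorem~\ref{t.comp}. Section~\ref{s.warm} contains the easy bounds. In Section~\ref{s.proofs} we derive the three theorems above from Theorem~\ref{t.comp}, which is proved in Section~\ref{s.comp}. Statements from \cite{GV19} are numbered as in the arXiv version.

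\section{Background and outline of proof}\label{s.back}

\subsection{Arm events and notation}\label{ss.arm}

Both lattices have edges of length $1$ and a vertex at the origin. An edge of $\Z^2$ is identified with its midpoint, and $B(x,r)$ is the closed Euclidean disc. A function on $\Omega$ is \textbf{local} if it depends on finitely many bits. We write $\nabla_xh$ for the value of $h$ with $x$ open minus its value with $x$ closed. If $h$ is increasing and $\{0,1\}$-valued, then $x$ is \textbf{pivotal} when $\nabla_xh=1$.

Let $\alpha_1(R)=\E_{1/2}[f_R]$. Let $\alpha_1(r,R)$ and $\alpha_4(r,R)$ be the critical probabilities of one open arm and of four alternating arms across $[-R,R]^2\setminus(-r,r)^2$, and put $\alpha_4(R)=\alpha_4(1,R)$. We follow the conventions of \cite[Subsection 2.1]{GV19}. These quantities are quasi-multiplicative and are bounded above and below by powers of $r/R$. A union bound over the starting point of a crossing gives
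\begin{equation}\label{e.trivial}
\alpha_1(R)\ge c/R\,.
\end{equation}
Moreover, there is $\epsilon\in(0,1)$ such that
\begin{equation}\label{e.beffara}
\alpha_1(r,R)\,\alpha_4(r,R)\ge c\,(r/R)^{2-2\epsilon}\qquad(1\le r\le R)\,,
\end{equation}
see the appendix of \cite{GPS10} or \cite[(2.7)]{GV19}. For $l\ge1$ and $t\in(0,1]$, set
\[
\rho(l)=\inf\{r\ge1:\ r^2\alpha_4(r)\ge l\}\,,\qquad a(t)=\alpha_1(\rho(1/t))\,.
\]
Then $\rho(l)^2\alpha_4(\rho(l))\asymp l$. Kesten's scaling relations \cite{Kes87} (see also \cite{Nol08}) state that, in both models,
\begin{equation}\label{e.kesten}
\theta(1/2+t)\asymp a(t)\qquad(0<t\le1/2)\,.
\end{equation}
We also need the bound
\begin{equation}\label{e.reg}
a(st)\ge c\,s^{1-\epsilon}a(t)\qquad(0<s,t\le1)\,,
\end{equation}
which implies $\beta\le1-\epsilon$. To check it, let $r=\rho(1/t)$ and $R=\rho(1/(st))$. Quasi-multiplicativity gives $(R/r)^2\alpha_4(r,R)\asymp1/s$, and in particular $(R/r)^2\ge c/s$. By \eqref{e.beffara}, $\alpha_1(r,R)\ge cs(R/r)^{2\epsilon}\ge cs^{1-\epsilon}$.

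\subsection{The Fourier spectrum in the i.i.d.\ setting}

Let $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ refer to $L^2(\Pro_{1/2})$. For finite $S\subseteq\I$, let $\chi_S(\omega)=\prod_{x\in S}\omega_x$ and $\widehat h(S)=\ip{h}{\chi_S}$. Under the i.i.d.\ dynamics, the correlation of $h$ at times $0$ and $t$ is $\sum_S\widehat h(S)^2e^{-t|S|}$. Our only spectral input is the following theorem.

\begin{thm}[{\cite[Theorem 7.3 and Corollary 1.2]{GPS10}; see also \cite[Theorem 2.5]{GV19}}]\label{t.GPS}
The following holds in both models.
\begin{enumerate}
\item For all $l,R\ge1$, we have $\sum_{|S|<l}\widehat f_R(S)^2\le C\alpha_1(R)^2/\alpha_1(\rho(l))$.
\item For all $R\ge r\ge1$, we have $\sum_{|S|\le r^2\alpha_4(r)}\widehat f_R(S)^2\ge c\,\alpha_1(R)^2/\alpha_1(r)$.
\item If $t_nn^2\alpha_4(n)\to\infty$, then $\sum_{S\ne\emptyset}\widehat g_n(S)^2e^{-t_n|S|}\to0$. If $t_nn^2\alpha_4(n)\to0$, then $\sum_S\widehat g_n(S)^2(1-e^{-t_n|S|})\to0$.
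\end{enumerate}
\end{thm}

\subsection{Correlations and resolvents in the conservative case}

The operator $L$ generates a Feller process, and the local functions form a core for it \cite[Chapters I and VIII]{Lig05}. For local $h$, the change of variables $\omega\mapsto\omega^{xy}$ gives
\begin{equation}\label{e.inv}
\E_{1/2}[Lh]=\frac12\sum_x\widehat h(\{x\})\Big(\sum_yK(y,x)-\sum_yK(x,y)\Big)=0\,,
\end{equation}
so $\Pro_{1/2}$ is invariant.

We use two families of orthogonal projections. For a pair $\sigma=\{x,y\}$ of distinct bits, let
\[
X_\sigma h(\omega)=\tfrac12\big(h(\omega)-h(\omega^{xy})\big)\,.
\]
For a bit $x$, let
\[
N_xh(\omega)=\tfrac12\,\omega_x\nabla_xh(\omega)\,,\qquad\text{so that}\qquad N_x\chi_S=\un_{x\in S}\,\chi_S\,.
\]
The operators $e^{-sX_\sigma}$ and $e^{-sN_x}$ are self-adjoint and Markov. The first exchanges the two bits with probability $(1-e^{-s})/2$, and the second resamples $x$ with probability $1-e^{-s}$.

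Put $\overline K(\{x,y\})=(K(x,y)+K(y,x))/2$, so that $\sum_{\sigma\ni x}\overline K(\sigma)=1$ for every $x$. Taking the expectation of $L(h^2)-2hLh$ and using \eqref{e.inv}, we get for local $h$
\begin{equation}\label{e.dirichlet}
\ip{h}{-Lh}=\calE(h):=2\sum_\sigma\overline K(\sigma)\,\|X_\sigma h\|^2\,.
\end{equation}

For a local function $f$ and $t>0$, define
\[
\Phi_K(f,t)=\E\big[f(\omega_K(0))f(\omega_K(t))\big]\,,\qquad
\Gamma_K(f,t)=\int_0^\infty e^{-s}\,\Phi_K(f,st)\,ds=\ip{f}{(1-tL)^{-1}f}\,.
\]
On non-negative functions, both quantities are increasing in $f$, and
\begin{equation}\label{e.avg}
\int_0^t\Phi_K(f,s)\,ds\le3t\,\Gamma_K(f,t)\,.
\end{equation}
If $K$ is symmetric, then $-L$ is self-adjoint and non-negative. The inequality $e^{-u}\le(1+u)^{-1}$ then gives
\begin{equation}\label{e.sym}
\Phi_K(f,t)\le\Gamma_K(f,t)\,.
\end{equation}

The advantage of $\Gamma_K$ is that we may throw away most of the dynamics.

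\begin{lem}\label{l.var}
Let $M$ be a random finite set of pairs such that $\Pro[\sigma\in M]\le\overline K(\sigma)$ for all $\sigma$, and put $X_M=\sum_{\sigma\in M}X_\sigma$. Then, for local $f$ and $t>0$,
\[
\Gamma_K(f,t)\le\E\,\ip{f}{(1+tX_M)^{-1}f}\,.
\]
\end{lem}

\begin{proof}
Let $u=(1-tL)^{-1}f$. Approximating $u$ by local functions in the graph norm, and using \eqref{e.dirichlet} and Fatou's lemma, we get $\ip{u}{-Lu}\ge\calE(u)\ge\E\ip{u}{X_Mu}$. Hence
\[
\ip fu=\ip{(1-tL)u}{u}\ge\E\ip{u}{(1+tX_M)u}\,,
\]
and therefore
\[
\Gamma_K(f,t)=2\ip fu-\ip fu\le\E\big[2\ip fu-\ip{u}{(1+tX_M)u}\big]\,.
\]
Finally, $2\ip fu-\ip{u}{Gu}\le\ip{f}{G^{-1}f}$ for every bounded self-adjoint operator $G\ge1$.
\end{proof}

\subsection{Outline of proof and the comparison estimate}

The approach of \cite{GV19} is to show that small spectral sets are localized, and that the dynamics moves one of their points far away. This requires long jumps. We make no use of the geometry of spectral sets. Instead we show that, for percolation events, exchanging two bits is as effective as resampling them, up to a constant factor. This is false for general functions: parity is unchanged by exchanges.

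\begin{defi}\label{d.conn}
A \textbf{connection function} is the indicator of the event that some open path with all its vertices in $D$ joins $A$ to $A'$, where $D$ is a finite set of vertices and $A,A'\subseteq D$. Fix $b=153$ (the value is unimportant). A bit $x$ is \textbf{interior} for this function if all the vertices in $B(x,b+1)$ belong to $D\setminus(A\cup A')$. It is \textbf{exterior} if none of them belongs to $D$. It is \textbf{regular} if it is interior or exterior.
\end{defi}

Our surgery only applies to regular bits, and an arbitrary kernel may couple the bulk to the boundary. We deal with this by averaging over many positions of the boundary, which explains the form of the key estimate.

\begin{thm}\label{t.comp}
Let $f^1,\dots,f^m$ be connection functions, and let $f,F$ be local functions with $0\le f\le f^j\le F$ for all $j$. Assume that every bit, with at most $n_0$ exceptions, is regular for all but at most two of the $f^j$. Then, for every kernel $K$ and every $t\in(0,1]$,
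\[
\Gamma_K(f,t)\le\widehat F(\emptyset)^2+C\sum_{S\ne\emptyset}\frac{\widehat F(S)^2}{1+t|S|}+\frac8m\,\|F\|^2\,,
\]
where $C$ depends only on $n_0$ and on the lattice.
\end{thm}

The proof has three steps.
\begin{enumerate}
\item[A.] \textbf{Surgery.} If $x$ is pivotal and $y$ is any other bit, a bounded modification near $x$ and $y$ makes one of them pivotal and makes the other irrelevant for a purely local reason. For such local configurations, the effect of the exchange has a sign that does not depend on the rest of the plane.
\item[B.] \textbf{From exchanges to resampling.} Because of this sign, the effect of the exchange cannot cancel when noise is applied elsewhere. In a set of well-separated pairs, we can therefore replace the exchanges by resamplings, one pair at a time.
\item[C.] \textbf{Sparse matchings.} Every kernel dominates a random set of well-separated pairs which covers a positive fraction of any given large set with high probability. Lemma~\ref{l.var} reduces the problem to this set of pairs.
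\end{enumerate}

Several ingredients are borrowed. The variational argument in Lemma~\ref{l.var}, including the removal of the antisymmetric part of $L$, is standard for particle systems \cite{KLO12,LQSY04}. Monotonicity of exclusion sensitivity in the set of allowed exchanges was studied by Forsstr\"om \cite{For15}. Moving a pivotal point by a bounded modification is the idea of Aizenman and Grimmett \cite{AG91}. Such modifications are known to be delicate \cite{BBR14}, so we construct ours explicitly. Step~B is a replacement argument in the manner of Lindeberg, and positivity of the discrete gradient under noise is also exploited in \cite{GPS10,TV20}.

\section{Warm-up: the easy bounds}\label{s.warm}

Let $\calT_v$ be the set of times at which the vertex $v$ is in an infinite cluster.

\begin{prop}\label{p.upper}
For every kernel $K$, every vertex $v$ and every $t\in(0,1/4]$,
\begin{equation}\label{e.upper}
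\Pro\big[\calT_v\cap[0,t]\ne\emptyset\big]\le\theta(1/2+2t)\,.
\end{equation}
Moreover, $\dim_H\calT\le1-\beta$ a.s.
\end{prop}

\begin{proof}
We use \cite[Lemmas 3.1 and 3.2]{GV19}, which give the following. Sample a configuration from $\Pro_{1/2}$. Give each pair $\sigma$ an independent Poisson clock of rate $\overline K(\sigma)$, and open both bits of every pair whose clock rings before time $s\le1/2$. Then $v$ is in an infinite cluster with probability at most $\theta(1/2+s)$.

In the graphical construction of Appendix~\ref{a.graph}, the pair $\sigma$ rings at total rate $2\overline K(\sigma)$, and a bit changes only when it is involved in a ring. So all the configurations seen during $[0,t]$ lie below a configuration of the above type with $s=2t$. This proves \eqref{e.upper}.

Choose $t_k\to0$ such that $\theta(1/2+2t_k)=t_k^{\beta+o(1)}$. By stationarity, the expected number of intervals $[it_k,(i+1)t_k]$ that meet $\calT_v\cap[0,1]$ is at most $t_k^{\beta-1+o(1)}$. By Fatou's lemma, $\calT_v\cap[0,1]$ a.s.\ has zero $\gamma$-dimensional Hausdorff measure for each $\gamma>1-\beta$. Take the union over all vertices and all unit intervals.
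\end{proof}

The next lemma is a quantitative form, for increasing functions, of the fact from \cite{BGS13} that exclusion sensitivity implies noise sensitivity.

\begin{lem}\label{l.lower}
If $K$ is symmetric and $f$ is local and increasing, then
\[
\Phi_K(f,t)\ge\sum_S\widehat f(S)^2e^{-t|S|}\,.
\]
\end{lem}

\begin{proof}
Construct the process by exchanging each pair $\{x,y\}$ at rate $K(x,y)$, as in \cite[Appendix A]{GV19}. Let $U$ be the set of bits involved in no exchange up to time $t$. Condition on the clocks and on the initial states in $U$. The remaining bits are i.i.d., and $\omega_K(t)$ is obtained from $\omega_K(0)$ by permuting them. Thus $f(\omega_K(0))$ and $f(\omega_K(t))$ are increasing functions of these bits, and both have conditional mean $\sum_{S\subseteq U}\widehat f(S)\chi_S(\omega_K(0))$. The Harris inequality gives
\[
\Phi_K(f,t)\ge\sum_S\widehat f(S)^2\,\Pro[S\subseteq U]\,.
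\]
Since $S$ is involved in exchanges at rate at most $|S|$, we have $\Pro[S\subseteq U]\ge e^{-t|S|}$.
\end{proof}

\section{Exceptional times at criticality: proofs of Theorems~\ref{t.main}, \ref{t.corr} and~\ref{t.cross}}\label{s.proofs}

In this section we assume Theorem~\ref{t.comp}.

\begin{prop}\label{p.onearm}
For every kernel $K$, every $t\in(0,1]$ and every $R\ge1$,
\[
\Gamma_K(f_R,t)\le C\,\alpha_1(R)^2/a(t)\,.
\]
\end{prop}

\begin{proof}
For $R<40b$ the bound is trivial. Otherwise, put $m=\lfloor R/(40b)\rfloor$ and $R_j=R/2+10bj$ for $1\le j\le m$. Let $f^j$ be the connection function for which $D$ is the set of vertices in $[-R_j,R_j]^2$, $A=\{0\}$, and $A'$ is the set of vertices of $D$ within distance $2$ of $\partial[-R_j,R_j]^2$. Then $f_R\le f^j\le f_{R/2}$.

A bit outside $B(0,b+1)$ is regular for $f^j$ unless it is within distance $b+3$ of $\partial[-R_j,R_j]^2$, and this happens for at most one $j$. So Theorem~\ref{t.comp} applies with $F=f_{R/2}$ and with $n_0$ an absolute constant. By \eqref{e.trivial},
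\[
\|F\|^2/m\le C\alpha_1(R)/R\le C\alpha_1(R)^2\,.
\]
By item~1 of Theorem~\ref{t.GPS} and by \eqref{e.reg},
\[
\sum_S\frac{\widehat F(S)^2}{1+t|S|}\le\sum_{k\ge0}2^{1-k}\sum_{|S|<2^k/t}\widehat F(S)^2
\le C\alpha_1(R)^2\sum_{k\ge0}\frac{2^{-k}}{a(2^{-k}t)}\le C\,\frac{\alpha_1(R)^2}{a(t)}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The upper bounds follow from Proposition~\ref{p.upper}, \eqref{e.kesten} and \eqref{e.reg}. For the lower bounds we use the second moment method as in \cite{SS10}. Fix $t\in(0,1/4]$ and $\gamma\in(0,1-\beta)$. Consider the random measure on $[0,t]$ and its energy
\[
\mu_R(ds)=\frac{f_R(\omega_K(s))}{\alpha_1(R)}\,ds\,,\qquad W_R=\iint|s-s'|^{-\gamma}\,\mu_R(ds)\,\mu_R(ds')\,.
\]
The total mass $|\mu_R|$ has mean $t$. By stationarity, \eqref{e.avg} and Proposition~\ref{p.onearm},
\[
\E\big[|\mu_R|^2\big]\le\frac{2t}{\alpha_1(R)^2}\int_0^t\Phi_K(f_R,s)\,ds\le\frac{Ct^2}{a(t)}\,.
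\]
The Paley--Zygmund inequality gives $\Pro[|\mu_R|\ge t/2]\ge c_1a(t)$ for an absolute constant $c_1>0$. In the same way, splitting the integral dyadically,
\[
\E[W_R]\le\frac{2}{\alpha_1(R)^2}\int_0^1s^{-\gamma}\,\Phi_K(f_R,s)\,ds\le C\sum_{k\ge0}\frac{2^{-k(1-\gamma)}}{a(2^{-k})}\,.
\]
This series converges, because $a(2^{-k})\ge2^{-k(\beta+o(1))}$ by \eqref{e.kesten}. Hence there is $w<\infty$, independent of $R$, such that
\[
\Pro\big[|\mu_R|\ge t/2,\ W_R\le w\big]\ge c_1a(t)/2\,.
\]

With probability at least $c_1a(t)/2$, this event occurs for infinitely many integers $R$. Since $|\mu_R|^2\le W_R$, a subsequence of these measures converges weakly to some $\mu\ne0$. By lower semicontinuity $\mu$ has finite $\gamma$-energy, so it has no atom. Since $f_R$ decreases with $R$, the support of $\mu$ lies in the closure of $\{s:f_R(\omega_K(s))=1\}$ for every $R$. A time in all these closures is either in $\calT_0$ or is one of the countably many times at which some bit changes. So $\mu$ is carried by $\calT_0$, and Frostman's criterion gives
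\[
\Pro\big[\dim_H(\calT_0\cap[0,t])\ge\gamma\big]\ge c_1a(t)/2\,.
\]

Together with \eqref{e.kesten}, this proves the lower bound in item~2. By the zero-one law of Lemma~\ref{l.01}, it also shows that $\dim_H(\calT\cap[0,t])\ge\gamma$ a.s. By stationarity the same holds simultaneously for all intervals with rational endpoints. Letting $\gamma\nearrow1-\beta$ proves item~1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.corr}]
The upper bound follows from \eqref{e.sym}, Proposition~\ref{p.onearm} and \eqref{e.kesten}. For the lower bound, use Lemma~\ref{l.lower} and keep only the sets with $|S|\le r^2\alpha_4(r)$, where $r=\rho(1/t)$. For these sets $t|S|\le C$, so item~2 of Theorem~\ref{t.GPS} and \eqref{e.kesten} give the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cross}]
Item~2 follows from Lemma~\ref{l.lower} and item~3 of Theorem~\ref{t.GPS}, because the probability in question equals $2(\|g_n\|^2-\Phi_{K_n}(g_n,t_n))$. Lemma~\ref{l.lower} also shows that the covariance in item~1 is non-negative, so we only need to bound it from above.

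Let $n$ be large and $m=\lfloor\sqrt n\rfloor$. For $1\le j\le m$, let $g^j$ be the connection function for which $D$ is the set of vertices in
\[
[-n-10bj,\ n+10bj]\times[-n+10bj,\ n-10bj]\,,
\]
and $A$, $A'$ consist of the vertices of $D$ within distance $2$ of the left and right sides. Then $g^m\le g^j\le g_n$. A bit is within distance $b+3$ of a vertical side for at most one $j$, and of a horizontal side for at most one $j$. So Theorem~\ref{t.comp} applies with $f=g^m$, $F=g_n$ and $n_0=0$.

The sides have been moved by $o(n)$. By the usual RSW continuity of crossing probabilities (see e.g.\ \cite{SS11}), $\eta_n:=\Pro_{1/2}[g^m\ne g_n]$ tends to $0$. Using \eqref{e.sym}, we obtain
\[
\Phi_{K_n}(g_n,t_n)-\widehat g_n(\emptyset)^2\le2\eta_n+\frac8m+C\int_0^\infty e^{-s}\sum_{S\ne\emptyset}\widehat g_n(S)^2e^{-st_n|S|}\,ds\,.
\]
The integral tends to $0$ by item~3 of Theorem~\ref{t.GPS} and dominated convergence.
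\end{proof}

\section{Comparison with the i.i.d.\ dynamics: proof of Theorem~\ref{t.comp}}\label{s.comp}

In Subsections~\ref{ss.surgery} and~\ref{ss.replace}, $f$ is a fixed connection function with data $D,A,A'$. The words pivotal, interior and regular refer to $f$.

\subsection{The surgery}\label{ss.surgery}

\begin{defi}
A site $y$ of $\T$ is \textbf{screened} if its open neighbours form a connected set, possibly empty. An edge $y$ of $\Z^2$ is \textbf{screened} if one of its endpoints has no other open edge, or if its endpoints are joined by a path of open edges in $B(y,1)\setminus\{y\}$.
\end{defi}

Screening depends only on the bits in $B(y,1)\setminus\{y\}$. It holds when these bits are all open, and also when they are all closed. \emph{A regular bit which is screened is not pivotal.} For an exterior bit this is clear. For an interior bit, a self-avoiding open path from $A$ to $A'$ either cannot use it or can be rerouted around it inside $D$.

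We first move a pivotal point by a bounded distance, and screen a nearby bit in the process.

\begin{lem}\label{l.move}
Let $x$ be an interior bit, let $r\in\{1,\dots,18\}$, and let $z\ne x$ be a bit in $B(x,r)$. Assume that $x$ or $z$ is pivotal in $\omega$. Then there is a configuration $\omega'$, equal to $\omega$ outside $B(x,8r+9)$, in which $x$ is pivotal and $z$ is screened for both states of $x$.
\end{lem}

\begin{proof}
Put $k=4r+4$. All the modifications below take place in $B(x,2k+1)=B(x,8r+9)\subseteq B(x,b)$. Let $z'\in\{x,z\}$ be pivotal, and let $\omega^+$ and $\omega^-$ be $\omega$ with $z'$ open and closed respectively. Then $f(\omega^-)=0$. Fix a self-avoiding path $\lambda$ from $A$ to $A'$ in $D$ which is open in $\omega^+$. It must use $z'$.

\medskip\noindent\textbf{Edges of $\Z^2$.}
Let $p$ be an endpoint of $z$ which is not an endpoint of $x$. By the symmetries of the lattice, we may assume that $x$ joins $(0,0)$ to $(1,0)$ and that $p=(p_1,p_2)$ with $p_1\ge1$ and $p_2\ge0$. Consider the polygon
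\[
[-k,k]\times[0,k]\quad\text{if }p_2\ge1,\qquad
\big([-k,k]\times[0,k]\big)\cup\big([1,k]\times[-1,0]\big)\quad\text{if }p_2=0\,.
\]
Its boundary is a cycle $\calC$ that contains $x$. The vertex $p$ lies strictly inside $\calC$, because $\|p\|\le r+1$, and because $p_1\ge2$ in the second case. Let $H$ be the set of vertices on or inside $\calC$. It contains both endpoints of $z'$, and $H\subseteq D\setminus(A\cup A')$.

Let $u$ and $v$ be the first and the last vertex of $\lambda$ in $H$. They are distinct and lie on $\calC$. Obtain $\omega^0$ from $\omega$ by closing every edge with an endpoint in $H$, except the edge by which $\lambda$ arrives at $u$ and the edge by which it leaves $v$. Then $\omega^0\le\omega^-$, so $f(\omega^0)=0$. In $\omega^0$, $u$ is connected to $A$ and $v$ is connected to $A'$.

Obtain $\omega'$ from $\omega^0$ by opening the arc of $\calC$ from $u$ to $v$ that contains $x$. Then $f(\omega')=1$. The inner vertices of this arc are isolated in $\omega^0$, so closing $x$ leaves only two dead ends and gives $f=0$. Thus $x$ is pivotal in $\omega'$. All the edges at $p$ are closed and none of them is $x$, so $z$ is screened for both states of $x$.

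\medskip\noindent\textbf{Sites of $\T$.}
The graph distance from $x$ to $z$ is at most $2r$. Among the three lattice lines through $x$, choose one, $\ell$, that does not contain $z$. Let $H$ be the ball of radius $k$ for the graph distance which lies on the same side of $\ell$ as $z$ and has a side contained in $\ell$ with midpoint $x$. Let $\calC$ and $\calC^+$ be the spheres of radii $k$ and $k+1$ with the same centre. Then $H\cup\calC^+\subseteq D\setminus(A\cup A')$.

At graph distance less than $k/2=2r+2$ from $x$, the hexagon $H$ coincides with a half-plane bounded by $\ell$. So $z$ and its neighbours lie in $H$, and the neighbours of $z$ in $\calC$ lie on $\ell$. There are either no such neighbours or two adjacent ones. Consequently,
\begin{equation}\label{e.screen}
\text{$z$ is screened whenever all the sites of $H\setminus\calC$ are closed.}
\end{equation}

Let $u$ and $v$ be the first and the last site of $\lambda$ in $H\cup\calC^+$. Both lie in $\calC^+$. Obtain $\omega^0$ from $\omega$ by closing all the sites of $H\cup\calC^+$ other than $u$ and $v$. As before, $f(\omega^0)=0$, while $u$ is connected to $A$ and $v$ to $A'$ in $\omega^0$. In particular $u$ and $v$ are distinct and not adjacent.

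Let $J_u$ and $J_v$ be the sets of neighbours of $u$ and $v$ in $\calC$. Each is either a single corner of $\calC$ or a pair of consecutive sites. We claim that $\calC$ is covered by two arcs, each a proper subset of $\calC$, and each meeting $J_u$ exactly in its first site and $J_v$ exactly in its last site.
\begin{itemize}
\item If $J_u\cap J_v=\emptyset$, take the two arcs that join $J_u$ to $J_v$ on either side. They cover $\calC$ since $|J_u|,|J_v|\le2$. If one of the two sets has two sites, each arc omits one of them. Otherwise the two sets are distinct corners, which are not adjacent. In both cases the arcs are proper.
\item Suppose that $w\in J_u\cap J_v$. A site of $\calC$ that is not a corner has exactly two neighbours in $\calC^+$, and they are adjacent. So $w$ is a corner, and $u,v$ are the two ends of the path formed by its three neighbours in $\calC^+$. Thus $J_u=\{w^-,w\}$ and $J_v=\{w,w^+\}$, where $w^-$ and $w^+$ are the two neighbours of $w$ in $\calC$. Take the arcs $\{w\}$ and $\calC\setminus\{w\}$.
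\end{itemize}

Let $P$ be one of the two arcs that contains $x$, and obtain $\omega'$ from $\omega^0$ by opening $P$. Then $f(\omega')=1$. Since $\calC$ is an induced cycle and $P\ne\calC$, the set $P\setminus\{x\}$ consists of two mutually non-adjacent pieces, possibly empty. The first is not adjacent to $v$ and the second is not adjacent to $u$. No other open site of $\omega^0$ is adjacent to $H$. So opening $P\setminus\{x\}$ merges no two clusters of $\omega^0$, and $x$ is pivotal in $\omega'$. By \eqref{e.screen}, $z$ is screened for both states of $x$.
\end{proof}

Now let the two bits be at any distance from each other. It may be impossible to screen $y$ while keeping $x$ pivotal. Since an exchange is symmetric in $x$ and $y$, we can afford to reverse their roles in that case. For $\sigma=\{x,y\}$, write $\Lambda_\sigma$ for the set of bits in $B(x,b)\cup B(y,b)$.

\begin{lem}\label{l.pair}
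Let $\sigma=\{x,y\}$ be a pair of regular bits, and assume that $x$ is pivotal in $\omega$. Then there is a configuration $\omega'$, equal to $\omega$ outside $\Lambda_\sigma$, in which one bit of $\sigma$ is pivotal and the other is screened for both states of the first.
\end{lem}

\begin{proof}
Being pivotal and regular, $x$ is interior. If $\|x-y\|\le18$, apply Lemma~\ref{l.move} with $z=y$ and $r=18$, noting that $8\cdot18+9=b$.

Assume that $\|x-y\|>18$. Starting from $\omega$, close all the bits in $B(x,1)\cup B(y,1)$. By monotonicity, $f$ is now $0$. Open the bits of $B(y,1)$ one by one, and then those of $B(x,1)$. At the end $f$ equals $1$. So at some step the bit $z$ about to be opened is pivotal.

Suppose that $z\in B(x,1)$. At this step $B(y,1)$ is entirely open, so $y$ is screened. If $z=x$ we are done. If not, Lemma~\ref{l.move} with $r=1$ makes $x$ pivotal by a modification in $B(x,17)$, and this disc does not meet $B(y,1)$.

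Suppose that $z\in B(y,1)$. At this step $B(x,1)$ is entirely closed, so $x$ is screened. Since $z$ is pivotal, $y$ is not exterior, so it is interior. We conclude in the same way, with $x$ and $y$ interchanged.
\end{proof}

\subsection{From exchanges to resampling}\label{ss.replace}

Let $\Delta$ be the maximal number of bits in a disc of radius $b$, and put $C_0=4^{2\Delta}$.

\begin{lem}\label{l.local}
Let $\sigma=\{x,y\}$ be a pair of regular bits. Write configurations as $(\xi,\zeta)$, where $\xi$ is the restriction to $\Lambda_\sigma$ and $\zeta$ is the rest. Let
\[
g(\xi,\zeta)=\int f(\xi,\zeta')\,q(\zeta,d\zeta')
\]
for some Markov kernel $q$. Then
\[
\|N_xg\|^2+\|N_yg\|^2\le C_0\,\|X_\sigma g\|^2\,.
\]
\end{lem}

\begin{proof}
Let $\eta$ range over the configurations on $\Lambda_\sigma\setminus\sigma$. For a function $h$, let $\partial h(\eta,\zeta)$ be the value of $h$ with $x$ open and $y$ closed, minus its value with $x$ closed and $y$ open. Let $G$ be the set of those $\eta$ for which one bit of $\sigma$ is screened for both states of the other.

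Take $\eta\in G$. If the screened bit is $y$, then, given $\eta$, the function $f$ does not depend on $\omega_y$, so $\partial f(\eta,\zeta')=\nabla_xf\ge0$ for all $\zeta'$. If it is $x$, then $\partial f(\eta,\zeta')=-\nabla_yf\le0$ for all $\zeta'$. In both cases the sign does not depend on $\zeta'$, and therefore
\begin{equation}\label{e.sign}
|\partial g(\eta,\zeta)|=\int|\partial f(\eta,\zeta')|\,q(\zeta,d\zeta')\qquad(\eta\in G)\,.
\end{equation}
By Lemma~\ref{l.pair}, for all $\xi$ and $\zeta'$,
\[
0\le\nabla_xf(\xi,\zeta')\le\sum_{\eta\in G}|\partial f(\eta,\zeta')|\,.
\]
Integrating against $q(\zeta,d\zeta')$ and using \eqref{e.sign}, we get
\[
0\le\nabla_xg(\xi,\zeta)\le\sum_\eta|\partial g(\eta,\zeta)|\,.
\]
There are $2^{|\Lambda_\sigma|-2}$ values of $\eta$, so the Cauchy--Schwarz inequality gives $\|\nabla_xg\|^2\le4^{|\Lambda_\sigma|-2}\|\partial g\|^2$. The same holds with $y$ in place of $x$. To conclude, note that $\|N_xg\|^2=\frac14\|\nabla_xg\|^2$, that $\|X_\sigma g\|^2=\frac18\|\partial g\|^2$, and that $|\Lambda_\sigma|\le2\Delta$.
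\end{proof}

Write $\sigma\sim\sigma'$ if $\sigma\ne\sigma'$ and $\sigma'$ meets $\Lambda_\sigma$. This relation is symmetric. A set $M$ of pairs is \textbf{sparse} if no two of its elements are related by $\sim$. Let $V(M)$ be the union of the pairs in $M$. For finite $M$, put $N_M=\sum_{x\in V(M)}N_x$, so that
\[
N_M\chi_S=|S\cap V(M)|\,\chi_S\,.
\]
Finally, let $\kappa=1/(2C_0)$.

\begin{prop}\label{p.replace}
Let $M$ be a finite sparse set of pairs of regular bits. Then, for all $s\in[0,1]$,
\[
\ip{f}{e^{-sX_M}f}\le\ip{f}{e^{-\kappa sN_M}f}\,.
\]
\end{prop}

\begin{proof}
For $\sigma=\{x,y\}$ write $N_\sigma=N_x+N_y$. Operators attached to different pairs of $M$ commute. We replace the factors $e^{-sX_\sigma}$ by $e^{-\kappa sN_\sigma}$ one at a time, and check that each replacement can only increase the quadratic form.

When the turn of $\sigma$ comes, the product of the other factors is $Q^2$, where $Q$ is a product of operators $e^{-sX_{\sigma'}/2}$ or $e^{-\kappa sN_{\sigma'}/2}$ over $\sigma'\in M\setminus\{\sigma\}$. The operator $Q$ is self-adjoint and Markov. Since $M$ is sparse, it acts only on bits outside $\Lambda_\sigma$. So Lemma~\ref{l.local} applies to $g=Qf$. Using that $X_\sigma$ is a projection, that $1-e^{-s}\ge s/2$ on $[0,1]$, and that $1-u\le e^{-u}$, we get
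\begin{align*}
\ip{f}{Q^2e^{-sX_\sigma}f}&=\|g\|^2-(1-e^{-s})\|X_\sigma g\|^2\\
&\le\|g\|^2-\kappa s\,\ip{g}{N_\sigma g}\\
&\le\ip{g}{e^{-\kappa sN_\sigma}g}=\ip{f}{Q^2e^{-\kappa sN_\sigma}f}\,.\qedhere
\end{align*}
\end{proof}

\subsection{A random sparse matching}

Put $\delta=1/(4\Delta)$.

\begin{lem}\label{l.matching}
For every kernel $K$ there is a random sparse set of pairs $M$ such that $\Pro[\sigma\in M]\le\overline K(\sigma)$ for every pair $\sigma$ and, for every finite non-empty $S\subseteq\I$,
\[
\Pro\big[|S\cap V(M)|<\delta|S|/4\big]\le\frac{48}{\delta|S|}\,.
\]
\end{lem}

\begin{proof}
Select each pair $\sigma$ independently with probability $q_\sigma=\delta\overline K(\sigma)$. Let $M$ consist of the selected pairs $\sigma$ for which no $\sigma'\sim\sigma$ is selected. This set is sparse. For every $\sigma$,
\begin{equation}\label{e.half}
\sum_{\sigma'\sim\sigma}q_{\sigma'}\le\delta|\Lambda_\sigma|\le\frac12\,,
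\end{equation}
so $q_\sigma/2\le\Pro[\sigma\in M]\le q_\sigma$.

Write $Z=|S\cap V(M)|=\sum_\sigma|\sigma\cap S|\,\un_{\sigma\in M}$. Since $\sum_\sigma|\sigma\cap S|\,q_\sigma=\delta|S|$, we have $\E[Z]\ge\delta|S|/2$.

Consider two distinct pairs $\sigma,\sigma'$. If $\sigma\sim\sigma'$, the events $\{\sigma\in M\}$ and $\{\sigma'\in M\}$ are disjoint, so their covariance is at most $0$. Otherwise,
\[
\Pro[\sigma\in M]\,\Pro[\sigma'\in M]=\Pro[\sigma,\sigma'\in M]\prod_{\tau:\ \tau\sim\sigma,\ \tau\sim\sigma'}(1-q_\tau)\,,
\]
so their covariance is at most $q_\sigma q_{\sigma'}\sum_{\tau:\,\tau\sim\sigma,\,\tau\sim\sigma'}q_\tau$. Using \eqref{e.half} twice,
\[
\mathrm{Var}(Z)\le\sum_\sigma|\sigma\cap S|\,q_\sigma\Big(2+2\sum_{\tau\sim\sigma}q_\tau\sum_{\sigma'\sim\tau}q_{\sigma'}\Big)\le3\delta|S|\,.
\]
Chebyshev's inequality completes the proof.
\end{proof}

\subsection{End of the proof}

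\begin{proof}[Proof of Theorem~\ref{t.comp}]
Let $\I_F$ be a finite set of bits that determines $F$, and let $M$ be given by Lemma~\ref{l.matching}. Let $M_j$ be the set of pairs in $M$ that meet $\I_F$ and whose two bits are regular for $f^j$. This set is finite and sparse. For each $j$,
\begin{align*}
\Gamma_K(f,t)\le\Gamma_K(f^j,t)
&\le\E\int_0^\infty e^{-s}\,\ip{f^j}{e^{-stX_{M_j}}f^j}\,ds\\
&\le\E\int_0^\infty e^{-s}\,\ip{f^j}{e^{-\kappa t(s\wedge1)N_{M_j}}f^j}\,ds\\
&\le\E\int_0^\infty e^{-s}\,\ip{F}{e^{-\kappa t(s\wedge1)N_{M_j}}F}\,ds\,.
\end{align*}
The first line uses Lemma~\ref{l.var}. For the second, we use $X_{M_j}\ge0$ to lower the time from $st$ to $t(s\wedge1)\le1$, and then apply Proposition~\ref{p.replace}. The third holds because the operator is Markov and $0\le f^j\le F$.

Define $\psi(u)=\int_0^\infty e^{-s-u(s\wedge1)}\,ds$ for $u\ge0$. This function is decreasing, $\psi(0)=1$, and
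\[
\psi(u)\le\frac1{1+u}+e^{-u}\le\frac2{1+u}\,.
\]
Expanding $F$ in the Fourier basis and averaging over $j$, we obtain
\begin{equation}\label{e.weights}
\Gamma_K(f,t)\le\sum_{S\subseteq\I_F}\widehat F(S)^2\,w(S)\,,\qquad
w(S):=\frac1m\sum_{j=1}^m\E\,\psi\big(\kappa t\,|S\cap V(M_j)|\big)\le1\,.
\end{equation}
It remains to show that, for $\emptyset\ne S\subseteq\I_F$,
\begin{equation}\label{e.goal}
w(S)\le\frac8m+\frac{C}{1+t|S|}\,.
\end{equation}
If $|S|<32n_0/\delta$, this follows from $w(S)\le1$ and $t\le1$. So assume that $|S|\ge32n_0/\delta$.

Let $Z=|S\cap V(M)|$. A point of $S\cap V(M)$ is missing from $V(M_j)$ only if its pair contains a bit that is not regular for $f^j$. At most $2n_0$ points belong to a pair containing one of the $n_0$ exceptional bits. Every other point is missing for at most four values of $j$. By Markov's inequality in the variable $j$, for all but at most eight values of $j$,
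\[
|S\cap V(M_j)|\ge Z/2-2n_0\,.
\]
On the event $\{Z\ge\delta|S|/4\}$, the right-hand side is at least $\delta|S|/16$. Lemma~\ref{l.matching} therefore gives
\[
w(S)\le\frac8m+\frac{48}{\delta|S|}+\frac{2}{1+\kappa\delta t|S|/16}\,.
\]
Since $t\le1$, we have $1/|S|\le2/(1+t|S|)$, and \eqref{e.goal} follows. Inserting \eqref{e.goal} in \eqref{e.weights} and using Parseval's identity proves the theorem.
\end{proof}

\section{Open questions}

\begin{enumerate}
\item \textbf{Fixed times for asymmetric kernels.} Without symmetry, we only bound correlations after averaging in time. This suffices for Theorem~\ref{t.main}. Do Theorems~\ref{t.corr} and~\ref{t.cross} hold for all kernels?

\item \textbf{Non-monotone events.} For the i.i.d.\ dynamics on $\T$, the times with both an open and a closed infinite cluster have dimension $2/3$ \cite{TV20}. Is this true for every kernel? The identity \eqref{e.sign} uses monotonicity.

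\item \textbf{Scaling limit.} It is suggested in \cite[Remark 1.8]{GV19} that, for symmetric translation-invariant kernels on $\T$, the process has the same scaling limit as the i.i.d.\ dynamics, up to a linear change of time. Our estimates identify the time scale, but they lose constant factors and do not identify the limit.
\end{enumerate}

\appendix

\section{Appendix: graphical construction and zero-one law}\label{a.graph}

We recall the usual construction. To each ordered pair $(x,y)$ attach a Poisson clock of rate $K(x,y)$, independently of the other clocks and of the initial configuration. When it rings, replace $(\omega_x,\omega_y)$ by $(\omega_x\wedge\omega_y,\ \omega_x\vee\omega_y)$.

To see that this defines a process, fix $T>0$ and a finite set $\Lambda$ of bits. Go backwards from time $T$, starting with the set $\Lambda$. Each time a ring involves a bit of the current set, record the ring and add its other bit to the set. Every bit is involved in rings at rate $2$, so the size of the set is dominated by a Yule process, and only finitely many rings are recorded. Applying them in chronological order determines the evolution in $\Lambda$ during $[0,T]$. The resulting process has generator $L$.

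\begin{lem}\label{l.01}
For every kernel $K$ and every $T>0$, the random variable $\dim_H(\calT\cap[0,T])$ is a.s.\ constant.
\end{lem}

\begin{proof}
The process is a function of countably many independent variables: the initial states and the clocks. Resample finitely many of them. The two sets of data differ in $k_0<\infty$ initial states and, a.s., in $k_1<\infty$ rings during $[0,T]$.

Fix a finite set $\Lambda$ and perform the backward exploration with the rings of both sets of data. Apply the recorded rings in order to the two initial configurations. A ring common to both does not increase the number of bits at which the configurations disagree, since sorting two coordinates is a contraction in $\ell^1$. Any other ring increases this number by at most $2$. So, at all times in $[0,T]$, the two processes disagree on at most $k_0+2k_1$ bits of $\Lambda$.

This bound does not depend on $\Lambda$, so at each time the two configurations differ in finitely many bits. They therefore have the same exceptional times in $[0,T]$. Kolmogorov's zero-one law gives the result.
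\end{proof}

\addcontentsline{toc}{section}{Bibliography}

\begin{thebibliography}{LQSY04}

\bibitem[AG91]{AG91}
Michael Aizenman and Geoffrey Grimmett.
\newblock Strict monotonicity for critical points in percolation and ferromagnetic models.
\newblock {\em J. Stat. Phys.}, 63:817--835, 1991.

\bibitem[BBR14]{BBR14}
Paul Balister, B\'ela Bollob\'as, and Oliver Riordan.
\newblock Essential enhancements revisited.
\newblock arXiv:1402.0834, 2014.

\bibitem[BGS13]{BGS13}
Erik I. Broman, Christophe Garban, and Jeffrey E. Steif.
\newblock Exclusion sensitivity of Boolean functions.
\newblock {\em Probab. Theory Related Fields}, 155:621--663, 2013.

\bibitem[BKS99]{BKS99}
Itai Benjamini, Gil Kalai, and Oded Schramm.
\newblock Noise sensitivity of Boolean functions and applications to percolation.
\newblock {\em Publ. Math. IH\'ES}, 90:5--43, 1999.

\bibitem[For15]{For15}
Malin Pal\"o Forsstr\"om.
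\newblock Monotonicity properties of exclusion sensitivity.
\newblock arXiv:1503.05735, 2015.

\bibitem[GPS10]{GPS10}
Christophe Garban, G\'abor Pete, and Oded Schramm.
\newblock The Fourier spectrum of critical percolation.
\newblock {\em Acta Math.}, 205:19--104, 2010.

\bibitem[GV19]{GV19}
Christophe Garban and Hugo Vanneuville.
\newblock Exceptional times for percolation under exclusion dynamics.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 52:1--57, 2019. arXiv:1605.04766.

\bibitem[HPS97]{HPS97}
Olle H\"aggstr\"om, Yuval Peres, and Jeffrey E. Steif.
\newblock Dynamical percolation.
\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 33:497--528, 1997.

\bibitem[Kes87]{Kes87}
Harry Kesten.
\newblock Scaling relations for 2D-percolation.
\newblock {\em Comm. Math. Phys.}, 109:109--156, 1987.

\bibitem[KLO12]{KLO12}
Tomasz Komorowski, Claudio Landim, and Stefano Olla.
\newblock {\em Fluctuations in Markov processes}.
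\newblock Springer, 2012.

\bibitem[Lig05]{Lig05}
Thomas M. Liggett.
\newblock {\em Interacting particle systems}.
\newblock Classics in Mathematics. Springer, 2005.

\bibitem[LQSY04]{LQSY04}
Claudio Landim, Jeremy Quastel, Manfred Salmhofer, and Horng-Tzer Yau.
\newblock Superdiffusivity of asymmetric exclusion process in dimensions one and two.
\newblock {\em Comm. Math. Phys.}, 244:455--481, 2004.

\bibitem[LSW02]{LSW02}
Gregory F. Lawler, Oded Schramm, and Wendelin Werner.
\newblock One-arm exponent for critical 2D percolation.
\newblock {\em Electron. J. Probab.}, 7, no.~2, 2002.

\bibitem[Nol08]{Nol08}
Pierre Nolin.
\newblock Near-critical percolation in two dimensions.
\newblock {\em Electron. J. Probab.}, 13:1562--1623, 2008.

\bibitem[Ope26]{Ope26}
OpenAI.
\newblock Square-lattice FK interfaces and nested loops for $1\le q<4$.
\newblock Preprint, 23 September 2026, \url{https://github.com/openai/math}.

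\bibitem[SS10]{SS10}
Oded Schramm and Jeffrey E. Steif.
\newblock Quantitative noise sensitivity and exceptional times for percolation.
\newblock {\em Ann. of Math. (2)}, 171:619--672, 2010.

\bibitem[SS11]{SS11}
Oded Schramm and Stanislav Smirnov.
\newblock On the scaling limits of planar percolation.
\newblock {\em Ann. Probab.}, 39:1768--1814, 2011.

\bibitem[SW01]{SW01}
Stanislav Smirnov and Wendelin Werner.
\newblock Critical exponents for two-dimensional percolation.
\newblock {\em Math. Res. Lett.}, 8:729--744, 2001.

\bibitem[TV20]{TV20}
Vincent Tassion and Hugo Vanneuville.
\newblock Noise sensitivity of percolation via differential inequalities.
\newblock arXiv:2011.04572, 2020.

\end{thebibliography}

\end{document}
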